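\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\sHom}{\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[A negative answer to Atiyah's question]{Holomorphic connections without flat connections:\\ a negative answer to Atiyah's question}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32L05, 14J60, 53C07, 14J27}

\begin{abstract}
Atiyah asked in 1957 whether a holomorphic vector bundle on a compact K\"ahler manifold that admits a holomorphic connection must admit a flat one. We show that the answer is no, already in rank two on a projective surface. Our example remains a counterexample after pull-back by any surjective map from a compact K\"ahler manifold. Its projectivization is a projective threefold with split tangent bundle whose universal cover is not a product. We also determine exactly when the answer is positive for K\"ahler surfaces not of general type, and for products of two curves.
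\end{abstract}

\maketitle

\section{Introduction}

Atiyah \cite{At} proved that a holomorphic vector bundle with a holomorphic connection on a compact K\"ahler manifold has vanishing real Chern classes, just as a flat bundle does. He asked:

\begin{quote}
\emph{If a holomorphic vector bundle on a compact K\"ahler manifold admits a holomorphic connection, does it admit a flat holomorphic connection?}
\end{quote}

We say that a manifold has the \emph{Atiyah property} if the answer is yes for all vector bundles on it.

\subsection*{Previous results}
The answer is yes on curves and for line bundles, because in these cases every holomorphic connection is flat. By Simpson's work \cite[\S3]{Si} (see also \cite{De}), every iterated extension of unitary flat bundles on a compact K\"ahler manifold has a flat connection. On a projective manifold this covers all semistable bundles with vanishing Chern classes. Biswas \cite{Bi} obtained a positive answer for certain projective manifolds with tangent bundle of nonnegative degree. On rationally connected manifolds, bundles with a holomorphic connection are trivial; see \cite{BS} for a recent generalization.

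In their study of branched Cartan geometries, Biswas and Dumitrescu \cite[Theorem 6.2]{BD1} proved the Atiyah property for simply connected K\"ahler Calabi--Yau manifolds. They later extended this to all compact K\"ahler manifolds with $c_1=0$ \cite{BD2}. Negative examples are known for principal bundles whose structure group is a compact torus; they go back to Murakami (see \cite[\S1]{BD2}). To our knowledge, the question for vector bundles has remained open, even on projective surfaces.

\subsection*{New results}
We give a counterexample of the smallest possible rank and dimension.

\begin{mainthm}\label{A}
There exist a smooth complex projective surface $X$ and a rank two vector bundle $E$ on $X$, with trivial determinant, such that:
\begin{enumerate}
\item[(i)] $E$ admits a holomorphic connection;
\item[(ii)] $E$ admits no flat holomorphic connection. More generally, $h^*E$ admits none, for any surjective holomorphic map $h\colon Z\to X$ from a compact K\"ahler manifold.
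\end{enumerate}
\end{mainthm}

The surface is a semistable model of the family of genus two curves $y^2=x(x^4+tx^2+1)$ over a suitable branched cover of the $t$-line.

\begin{maincor}\label{B}\leavevmode
\begin{enumerate}
\item[(a)] The surface $X$ carries counterexamples of every rank $r\ge2$.
\item[(b)] Every projective manifold of dimension at least two is the image, under a generically finite morphism, of a projective manifold carrying a rank two counterexample.
\item[(c)] The tangent bundle of the projective threefold $\PP(E)$ is a direct sum of subbundles of ranks one and two. Its universal cover is not a product of two complex manifolds of positive dimension.
\end{enumerate}
\end{maincor}

Beauville \cite{Be} conjectured that a splitting of the tangent bundle of a compact K\"ahler manifold, perhaps under the assumption that the summands are integrable, gives a splitting of the universal cover. The form of the conjecture stated in \cite[Conjecture 1.1]{Ho} asserts that the universal cover is a product even without integrability. Part (c) disproves this form. The integrable form was proved in \cite{BPT} when one summand has rank one, and a proof for any two integrable summands is given in the recent preprint \cite{OA}. In Beauville's own non-integrable example the universal cover is still a product.

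The next two theorems settle Atiyah's question for two classical classes of surfaces.

\begin{mainthm}\label{C}
Let $X$ be a compact K\"ahler surface that is not of general type. Then $X$ fails to have the Atiyah property if and only if it has an elliptic fibration $f\colon X\to C$ with nonconstant $j$-invariant and
\[
\delta(f):=2g(C)-2+\sum_{c\in C}\Bigl(1-\frac1{m_c}\Bigr)>0 .
\]
Here $m_c$ is the multiplicity of the fibre over $c$, that is, the greatest common divisor of the multiplicities of its components.
\end{mainthm}

\begin{mainthm}\label{D}
A product of two compact Riemann surfaces has the Atiyah property if and only if one of the factors has genus at most one.
\end{mainthm}

\subsection*{The idea}
The obstruction to a holomorphic connection on $E$ lies in $H^1(X,\mathcal End\,E\otimes\Omega^1_X)$. Suppose that $X$ is fibred in curves $F$ that vary in moduli. Then $\Omega^1_X|_F$ is a nonsplit extension of $K_F$ by $\OO_F$, and the Kodaira--Spencer map kills part of its first cohomology. We use this to twist a flat bundle pulled back from the base, so that it becomes nontrivial on the fibres while keeping a connection. The use of the Kodaira--Spencer map was suggested by Manin's work on Picard--Fuchs operators \cite{Ma}. The shortest counterexample is in Proposition \ref{ellneg}, which depends only on Section \ref{prelim}. Theorem \ref{D} uses a different construction.

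All our examples have infinite fundamental group. We do not decide whether simply connected compact K\"ahler manifolds have the Atiyah property.

\section{Preliminaries}\label{prelim}

Manifolds are connected. Bundles and connections are holomorphic. A bundle is called \emph{flat} if it admits a flat connection. The \emph{second fundamental form} of a subbundle $E'$ of $(E,\nabla)$ is the $\OO$-linear map $E'\to(E/E')\otimes\Omega^1$ induced by $\nabla$. It vanishes exactly when $\nabla$ preserves $E'$. On a compact K\"ahler manifold, a subbundle of nonzero degree is never preserved, by Atiyah's theorem. On a compact curve, a bundle has a connection if and only if all its indecomposable summands have degree zero (the Weil--Atiyah theorem \cite{At}).

\begin{lemma}\label{ext}
Let $A$ and $B$ be bundles with connections on a complex manifold, and let $0\to A\to E\to B\to0$ have class $\varepsilon\in H^1(\sHom(B,A))$. Then $E$ has a connection that preserves $A$ and induces the given connections if and only if $\nabla\varepsilon=0$ in $H^1(\sHom(B,A)\otimes\Omega^1)$.
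\end{lemma}

\begin{proof}
Here $\nabla$ acts on cohomology as a map of sheaves of vector spaces. Choose local splittings, with differences $\varepsilon_{jl}$. In the $j$-th splitting such a connection has the form $\left(\begin{smallmatrix}\nabla&c_j\\0&\nabla\end{smallmatrix}\right)$. These local connections agree if and only if $c_l-c_j=\nabla\varepsilon_{jl}$.
\end{proof}

\subsection{The uniformizing bundle}\label{unif}
We recall a classical construction \cite{Gu}. Let $C=\Gamma\backslash\mathbb H$ be a compact curve of genus at least two, and lift $\Gamma$ to $\mathrm{SL}_2(\R)$. Let $(V_C,\nabla_0)$ be the associated flat bundle of rank two. If $u$ is the coordinate of $\mathbb H$, used as a local coordinate on $C$, then $v_1=(u,1)$ and $v_2=(1,0)$ form a local frame with
\[
\nabla_0v_1=v_2\,du,\qquad \nabla_0v_2=0 .
\]
The vector $v_1$ spans a line subbundle $L\subset V_C$ with quotient $L^{-1}$. Its second fundamental form is an isomorphism and identifies $L^2=\sHom(V_C/L,L)$ with $K_C$. In this way a form $b\,du$ is regarded as the endomorphism $\left(\begin{smallmatrix}0&b\\0&0\end{smallmatrix}\right)$ of $V_C$.

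\subsection{Covers with prescribed ramification}\label{covers}
Let $C$ be a compact curve and let $m_c\geq1$ be integers, almost all equal to $1$, with $2g(C)-2+\sum(1-1/m_c)>0$. Then there is a finite Galois cover $C'\to C$ whose ramification index over each point $c$ is exactly $m_c$, and $g(C')\ge2$. It corresponds to a torsion-free normal subgroup of finite index in the Fuchsian group uniformizing the orbifold $(C,(m_c))$.

\section{The rank two example}\label{ranktwo}

\subsection{The surface}
Write $i=\sqrt{-1}$. For $t\in\C$, let $F_t$ be the double cover of $\PP^1$ given by
\[
y^2=x(x^4+tx^2+1).
\]
It is smooth of genus two for $t\ne\pm2$. The curves $F_{\pm2}$ are irreducible stable curves with two nodes, so the family is not isotrivial. The family has the automorphisms
\[
\sigma(x,y)=(-x,\,iy),\qquad \tau(x,y)=(1/x,\,y/x^3).
\]
The forms $dx/y$ and $x\,dx/y$ are eigenvectors of $\sigma^*$ with eigenvalues $i$ and $-i$. The map $\tau^*$ exchanges them up to sign.

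By stable reduction \cite{DM}, the family extends to a family of stable curves over some finite cover $C_0$ of the projective $t$-line, and $\sigma,\tau$ extend to it. For a finite cover $C\to C_0$, let $f\colon X\to C$ be the minimal resolution of the pulled-back family. Then $X$ is a smooth projective surface, the fibres of $f$ are reduced and nodal, and $\sigma,\tau$ act on $X$ over $C$. We have decompositions into line bundles
\[
f_*\omega_{X/C}=N\oplus N',\qquad R^1f_*\OO_X=(f_*\omega_{X/C})^*=M\oplus M',
\]
where $\sigma^*$ acts by $i$ on $N$ and $M$, and by $-i$ on $N'$ and $M'$. These line bundles are pulled back from $C_0$, and $\tau^*$ exchanges the two summands in each decomposition. Since the family is not isotrivial, $\deg f_*\omega_{X/C}>0$ \cite[III.18.2]{BHPV}. Hence $\deg N>0$.

Let $\Sigma\subset C$ be a finite set containing the critical values of $f$, and put $D=f^*\Sigma$. There is a $\sigma$-equivariant exact sequence
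\begin{equation}\label{logseq}
0\to f^*K_C(\Sigma)\to\Omega^1_X(\log D)\to\omega_{X/C}\to0 .
\end{equation}
Its connecting homomorphism is the Kodaira--Spencer map
\[
\kappa\colon f_*\omega_{X/C}\to K_C(\Sigma)\otimes R^1f_*\OO_X .
\]
Outside $\Sigma$ this is the derivative of the period map, so $\kappa\neq0$ by Torelli's theorem. As $\kappa$ commutes with $\sigma^*$, it is the sum of two maps $N\to K_C(\Sigma)\otimes M$ and $N'\to K_C(\Sigma)\otimes M'$. These are exchanged by $\tau^*$. So both are nonzero, and $\kappa$ is injective as a map of sheaves.

\begin{lemma}\label{base}
One can choose $C$ and $\Sigma$ so that $g(C)\ge2$, the map $\kappa$ is an isomorphism outside $\Sigma$, and there is a section $\alpha\in H^0(C,N(-2\Sigma))$ with no zeros outside $\Sigma$.
\end{lemma}

\begin{proof}
Let $\Sigma_0\subset C_0$ be a finite set of at least three points outside which the family is smooth and its Kodaira--Spencer map is an isomorphism. Since $\deg N>0$, for some $k\geq1$ there is a nonzero section $\varphi$ of $N^k$ on $C_0$ that vanishes on $\Sigma_0$. Enlarge $\Sigma_0$ to the zero set of $\varphi$.

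By \S\ref{covers} there is a cover $C_1\to C_0$, with $g(C_1)\ge2$, that has ramification index $4k$ over $\Sigma_0$ and is unramified elsewhere. On $C_1$ the divisor of $\varphi$ is $kZ$, where $Z$ is supported over $\Sigma_0$ and has multiplicity at least $4$ at every point over $\Sigma_0$. The line bundle $N(-Z)$ is torsion, so it becomes trivial on a finite \'etale cover $C\to C_1$. Let $\Sigma$ be the preimage of $\Sigma_0$, and let $\alpha$ be a section of $N$ whose divisor is the pull-back of $Z$. Since $C\to C_0$ is \'etale outside $\Sigma$, the map $\kappa$ is an isomorphism there.
\end{proof}

Fix these data. Put $\RR=R^1f_*\Omega^1_X(\log D)$, and write $\RR_\lambda$ for the $\lambda$-eigensheaf of $\sigma^*$. From \eqref{logseq} we get an exact sequence
\[
f_*\omega_{X/C}\xrightarrow{\ \kappa\ }K_C(\Sigma)\otimes R^1f_*\OO_X\to\RR\to R^1f_*\omega_{X/C}=\OO_C ,
\]
and $\sigma^*$ acts trivially on the last term. Therefore
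\begin{equation}\label{eigen}
\RR_{-1}=0,\qquad \RR_i=\operatorname{coker}\bigl(\kappa\colon N\to K_C(\Sigma)\otimes M\bigr).
\end{equation}

\subsection{The bundle}
Put $W=\Omega^1_X(\log D)(-D)$. This is a subsheaf of $\Omega^1_X$, and \eqref{logseq} gives
\[
0\to f^*K_C\to W\to\omega_{X/C}(-D)\to0 .
\]
Regard $\alpha$ as a section of $\omega_{X/C}(-D)$. Cover $X$ by $\sigma$-invariant affine open sets $U_j$, and lift $\alpha$ to holomorphic $1$-forms $a_j\in W(U_j)$. Projecting to an eigenspace, we may assume that $\sigma^*a_j=i\,a_j$. The differences
\[
\beta_{jl}=a_j-a_l
\]
form a cocycle with values in $f^*K_C$. Its image in $H^0(C,K_C\otimes R^1f_*\OO_X)$ is $\kappa(\alpha)$, up to sign.

By \S\ref{unif}, the $\beta_{jl}$ are endomorphisms of $f^*V_C$, and the product of any two of them is zero. So $g_{jl}=1+\beta_{jl}$ is a multiplicative cocycle. \emph{We define $E$ by gluing the bundles $f^*V_C|_{U_j}$ with the $g_{jl}$.} A section of $E$ is a family $(s_j)$ with $s_j=g_{jl}s_l$. There is an exact sequence
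\begin{equation}\label{E}
0\to f^*L\to E\to f^*L^{-1}\to0
\end{equation}
with class $\pm[\beta]$. Since $\kappa(\alpha)$ has no zeros outside $\Sigma$, we have:
\begin{equation}\label{nonsplit}
\text{for each fibre $F$ over $C\setminus\Sigma$, the extension $0\to\OO_F\to E|_F\to\OO_F\to0$ is nonsplit.}
\end{equation}

\subsection{The connection}
Let $\Delta\subset C$ be a small disc with a coordinate $u$ as in \S\ref{unif}. We assume that $\Delta$ meets $\Sigma$ at most in its centre, and we translate $u$ so that the centre is $u=0$. On $X_\Delta=f^{-1}(\Delta)$ write $\beta_{jl}=b_{jl}\,du$. The $b_{jl}$ are holomorphic functions with $\sigma^*b_{jl}=i\,b_{jl}$.

\begin{lemma}\label{key}
The cochains $(a_j+a_l)\,b_{jl}$ and $db_{jl}$ are \v Cech coboundaries with values in $\Omega^1_X$ on $X_\Delta$.
\end{lemma}

\begin{proof}
Since $\Delta$ is Stein, $H^1(X_\Delta,\mathcal F)=H^0(\Delta,R^1f_*\mathcal F)$ for every coherent sheaf $\mathcal F$.

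The first cochain takes values in $W$. It is a cocycle, because
\begin{align*}
(a_j+a_l)b_{jl}+(a_l+a_m)b_{lm}-(a_j+a_m)b_{jm}
&=(a_l-a_m)b_{jl}-(a_j-a_l)b_{lm}\\
&=(b_{lm}b_{jl}-b_{jl}b_{lm})\,du=0 .
\end{align*}
The map $\sigma^*$ multiplies it by $i^2=-1$. But $R^1f_*W=\RR(-\Sigma)$ has no $(-1)$-eigenpart, by \eqref{eigen}. So this cocycle is a coboundary with values in $W\subset\Omega^1_X$.

The second cochain represents the class $d[b]$, which lies in the $i$-eigenspace of $H^1(X_\Delta,\Omega^1_X)$. If $\Delta\cap\Sigma=\emptyset$, this eigenspace is zero by \eqref{eigen} and Lemma \ref{base}.

Suppose now that $0\in\Sigma$. Choose generators $\alpha_0$ of $N|_\Delta$ and $e\in H^1(X_\Delta,\OO)$ of $M|_\Delta$, and write
\[
\kappa(\alpha_0)=\rho(u)\,\frac{du}u\otimes e .
\]
The function $\rho$ has no zeros outside $0$, and it annihilates $\RR_i|_\Delta$ by \eqref{eigen}. Since $u^2$ divides $\alpha$, we have $[b]=\phi(u)e$ with $\phi$ divisible by $u\rho$. Since $\rho$ divides $u\rho'$, both $\phi/u$ and $\phi'$ are divisible by $\rho$. The classes $de$ and $\frac{du}{u}e$ are sections of $\RR_i$. Hence
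\[
\frac{\phi}{u}\,de+\phi'\,\frac{du}{u}\,e=0\quad\text{in }H^1(X_\Delta,\Omega^1_X(\log D)).
\]
Multiplication by $u$ maps $\Omega^1_X(\log D)$ to $\Omega^1_X$, and it sends the left side to $\phi\,de+\phi'\,du\,e=d[b]$. So $d[b]=0$ in $H^1(X_\Delta,\Omega^1_X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(i)]
Call a connection on $E$, over an open subset of $X$, \emph{admissible} if on each $U_j$ it differs from $f^*\nabla_0$ by a trace-free endomorphism-valued $1$-form that preserves $f^*L$ and acts on $f^*L$ by $a_j$. Where admissible connections exist, they form an affine space under the sections of
\[
\sHom(f^*L^{-1},f^*L)\otimes\Omega^1_X=f^*K_C\otimes\Omega^1_X .
\]

We first work over $X_\Delta$. In the frame $(v_1,v_2)$ we have $g_{jl}=\left(\begin{smallmatrix}1&b_{jl}\\0&1\end{smallmatrix}\right)$. For any function $b$ and $1$-forms $a,c,\theta$, the matrix $g=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ satisfies
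\begin{equation}\label{gauge}
g^{-1}\begin{pmatrix}a&c\\ \theta&-a\end{pmatrix}g+g^{-1}dg
=\begin{pmatrix}a-b\theta&\ c+2ab-b^2\theta+db\\ \theta&-a+b\theta\end{pmatrix}.
\end{equation}
An admissible connection is given by matrices
\[
A_j=\begin{pmatrix}a_j&c_j\\ du&-a_j\end{pmatrix}
\qquad\text{with}\qquad A_l=g_{jl}^{-1}A_jg_{jl}+g_{jl}^{-1}dg_{jl}.
\]
We have $a_j-b_{jl}\,du=a_l$ by construction. So by \eqref{gauge} the only remaining condition is
\[
c_l-c_j=(a_j+a_l)\,b_{jl}+db_{jl}.
\]
Lemma \ref{key} provides holomorphic $1$-forms $c_j$ satisfying it. Thus there is an admissible connection over every $X_\Delta$.

Cover $C$ by such discs. The differences of the resulting connections form a $1$-cocycle on $C$ with values in $K_C\otimes f_*\Omega^1_X$. Since $\kappa$ is injective,
\[
K_C\subset f_*\Omega^1_X\subset f_*\Omega^1_X(\log D)=K_C(\Sigma).
\]
So $K_C\otimes f_*\Omega^1_X$ is a line bundle of degree at least $4g(C)-4>2g(C)-2$, and its $H^1$ vanishes. The local connections can therefore be corrected so that they glue to a connection on $E$.
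\end{proof}

\subsection{There is no flat connection}

\begin{proof}[Proof of Theorem \ref{A}(ii)]
Suppose that $h^*E$ has a flat connection $\nabla$. The induced connection on $\det h^*E=\OO_Z$ is $d+\gamma$ with $\gamma$ closed. Replacing $\nabla$ by $\nabla-\gamma/2$, we may assume that $\gamma=0$.

Put $q=f\circ h$, and let $\theta\in H^0(Z,\Omega^1_Z\otimes q^*K_C^{-1})$ be the second fundamental form of $q^*L$. It is nonzero, because $q^*L$ has positive degree. Choose linearly independent sections $\eta_1,\eta_2$ of $K_C$. The products $\eta_1\theta$ and $\eta_2\theta$ are holomorphic $1$-forms on the compact K\"ahler manifold $Z$, so they are closed. It follows that $d(q^*(\eta_1/\eta_2))\wedge\theta=0$, and hence $q^*du\wedge\theta=0$ for any local coordinate $u$ on $C$.

Let $F$ be the fibre of $f$ over a general point of $C$, and let $\Delta$ be a small disc centred at that point. Then $q$ is a proper submersion over $\Delta$. Choose a component $G$ of $h^{-1}(F)$ that maps onto $F$, and work on the component of $q^{-1}(\Delta)$ containing $G$. There, in the frame $(v_1,v_2)$, we have $\theta=w\,du$ with $w$ holomorphic. The fibres of $q$ in this component are compact and connected, so $w$ is a function of $u$. As the point is general, $\theta$ does not vanish identically along $G$. After shrinking $\Delta$, the function $w$ has no zeros.

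Over $h^{-1}(U_j)$, write the matrix of $\nabla$ as $\left(\begin{smallmatrix}a_j'&c_j'\\ \theta&-a_j'\end{smallmatrix}\right)$. The lower left entry of the curvature is
\[
d\theta+2\,\theta\wedge a_j'=2\,\theta\wedge a_j' .
\]
It vanishes, so $a_j'=\mu_j\theta$ for holomorphic functions $\mu_j$. By \eqref{gauge}, $a_l'=a_j'-(h^*b_{jl})\theta$. Hence $h^*b_{jl}=\mu_j-\mu_l$.

Thus the class $[b]|_F\in H^1(F,\OO_F)$, which is nonzero by \eqref{nonsplit}, pulls back to zero on $G$. But $H^1(F,\OO_F)\to H^1(G,\OO_G)$ is injective: it is the complex conjugate of the pull-back of holomorphic $1$-forms under a surjection of compact K\"ahler manifolds. This is a contradiction.
\end{proof}

\section{The universal cover, and the proof of Corollary \ref{B}}

We keep the notation of Section \ref{ranktwo}.

\begin{lemma}\label{pi1}
For a smooth fibre $F$ of $f$, the image of $\pi_1(F)\to\pi_1(X)$ has order at most two.
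\end{lemma}

\begin{proof}
All smooth fibres are isotopic in $X$. Lift the segment $-2\le t\le2$ to a path in $C$, and take for $F$ the fibre over the point of this path where $t=0$. Along the path, the stable fibres are the curves $F_t$.

For $-2<t<2$, the roots of $x^4+tx^2+1$ lie on the unit circle and divide it into four arcs. The preimages of these arcs in $F_t$ are simple closed curves $\gamma_1,\dots,\gamma_4$. Two of the arcs shrink to $x=\pm i$ as $t\to2$, and the other two shrink to $x=\pm1$ as $t\to-2$. So each $\gamma_j$ shrinks to a node of a stable fibre. The preimage of that node in $X$ is a point or a chain of smooth rational curves, and it has a simply connected neighbourhood. Hence each $\gamma_j$ is null-homotopic in $X$.

The inclusion $F\to X$ therefore extends to the complex $F^+$ obtained from $F$ by attaching a disc along each $\gamma_j$. Collapsing each new disc onto the corresponding arc is a homotopy equivalence. The result is the unit circle with two discs attached, namely the preimages in $F$ of $|x|<1$ and $|x|>1$. Both are attached by maps of degree $\pm2$. Thus $\pi_1(F^+)=\Z/2$.
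\end{proof}

Let $\widetilde X$ be the universal cover of $X$, let $F$ be a fibre over $C\setminus\Sigma$, and let $\widetilde F\subset\widetilde X$ be a component of its preimage. By Lemma \ref{pi1}, $\widetilde F$ is a compact curve of genus at least two. Pull-back is injective on $H^1(\OO)$, so by \eqref{nonsplit} the pull-back $E_{\widetilde F}$ of $E$ is a nonsplit extension of $\OO$ by $\OO$. In particular,
\begin{equation}\label{h0}
h^0(\widetilde F,E_{\widetilde F})=1 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{B}]
(a) The bundle $E\oplus\OO_X^{r-2}$ has a connection. By \eqref{h0} it is nontrivial on $\widetilde F$, whereas a flat bundle is trivial on $\widetilde X$.

(b) Let $Z_0$ be the given manifold. Choose a dominant rational map $Z_0\dashrightarrow\PP^2$ and a finite morphism $X\to\PP^2$. In $Z_0\times X$, take the closure of a component of the fibre product that dominates $Z_0$, and let $Z$ be a projective resolution of it. Then $Z\to Z_0$ is generically finite and surjective, and $Z\to X$ is surjective. Apply Theorem \ref{A}.

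(c) Let $Y=\PP(E)$. The horizontal distribution $H$ of a connection on $E$ gives $T_Y=T_{Y/X}\oplus H$. The universal cover $\widetilde Y=Y\times_X\widetilde X$ contains the compact ruled surface $R=\PP(E_{\widetilde F})$. Suppose that $\widetilde Y=Y_1\times Y_2$ with $\dim Y_1=1$. Both factors are simply connected.

If $Y_1$ is noncompact, then $R$ lies in a slice $\{y\}\times Y_2$, and so equals it. This is impossible, since $R$ is not simply connected.

So $Y_1=\PP^1$. Every rational curve in $X$ lies in a singular fibre of $f$. Hence each curve $\PP^1\times\{y\}$ that meets $R$ maps to a point of $X$, and is a fibre of the ruling of $R$. The projection $R\to Y_1$ then trivializes this ruling. Thus $E_{\widetilde F}$ is the sum of two copies of a line bundle, contradicting \eqref{h0}.
\end{proof}

\section{Surfaces not of general type}

In this section $X$ denotes an arbitrary compact K\"ahler surface. We use the classification of surfaces and the standard theory of elliptic fibrations \cite{BHPV}.

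\begin{lemma}\label{bir}
The Atiyah property is a bimeromorphic invariant of compact K\"ahler surfaces. It holds if the Kodaira dimension is $-\infty$ or $0$.
\end{lemma}

\begin{proof}
Let $\pi\colon X'\to X$ be the blow-up of a point, and let $E'$ be a bundle with a connection on $X'$. Then $E'$ is trivial on the exceptional curve. Since $H^1(\PP^1,\OO(n))=0$ for $n\ge0$, a trivialization extends to all infinitesimal neighbourhoods of that curve. By the theorem on formal functions, $E=\pi_*E'$ is locally free and $E'=\pi^*E$. By Hartogs' theorem, connections on $E$ and $E'$ correspond bijectively, and so do flat connections. This proves the invariance.

If the Kodaira dimension is $-\infty$, we may thus assume that $X=C\times\PP^1$. A bundle with a connection is trivial on each $\{c\}\times\PP^1$, so it is pulled back from its restriction to $C\times\{0\}$, which is flat. If the Kodaira dimension is $0$, the minimal model has vanishing real first Chern class, and \cite{BD2} applies.
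\end{proof}

\subsection{Counterexamples on elliptic surfaces}

\begin{proposition}\label{ellneg}
If $f\colon X\to C$ is an elliptic fibration with nonconstant $j$-invariant and $\delta(f)>0$, then $X$ does not have the Atiyah property.
\end{proposition}

\begin{proof}
By Lemma \ref{bir} we may take $f$ relatively minimal. We first assume that $g(C)\ge2$.

\emph{Construction.} Outside a finite subset of $C$, the map $f$ is smooth and the Kodaira--Spencer map $f_*\Omega^1_{X/C}\to K_C\otimes R^1f_*\OO_X$ is an isomorphism. Over this open set, the sequence $0\to f^*K_C\to\Omega^1_X\to\Omega^1_{X/C}\to0$ shows that:
\begin{itemize}
\item $f_*\Omega^1_X=K_C$;
\item the product map $\mu\colon K_C\otimes R^1f_*\OO_X\to R^1f_*\Omega^1_X$ is zero;
\item the map $R^1f_*\Omega^1_X\to R^1f_*\Omega^1_{X/C}$ is injective.
\end{itemize}
On a compact curve $F$ the map $d\colon H^1(\OO_F)\to H^1(K_F)$ is zero. So $d\colon R^1f_*\OO_X\to R^1f_*\Omega^1_X$ also vanishes over this open set.

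Hence, on all of $C$, the maps $\mu$ and $d$ take values in the torsion subsheaf of $R^1f_*\Omega^1_X$. Choose an effective divisor $B$ on $C$ whose ideal annihilates this torsion. For local sections $\phi$ of $\OO_C(-2B)$ and $e$ of $R^1f_*\OO_X$, we then have
\begin{equation}\label{dzero}
d(\phi e)=\phi\,de+\mu(d\phi\otimes e)=0 .
\end{equation}

Let $V=\operatorname{Sym}^kV_C$ with $k\geq1$, with its flat connection $\nabla$. The sheaf $R^1f_*\OO_X$ is a line bundle, and $V$ contains $L^k$, where $\deg L>0$. So for large $k$ there is a nonzero section of $V\otimes R^1f_*\OO_X(-2B)$. By the Leray sequence it lifts to a class $\varepsilon\in H^1(X,f^*V)$. Applying \eqref{dzero} in local flat frames of $V$ shows that $\nabla\varepsilon$ maps to zero in $H^0(C,V\otimes R^1f_*\Omega^1_X)$. Thus
\[
\nabla\varepsilon\in H^1(C,V\otimes f_*\Omega^1_X)\subset H^1(X,f^*V\otimes\Omega^1_X).
\]
Both maps in
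\[
H^1(C,V)\xrightarrow{\ \nabla\ }H^1(C,V\otimes K_C)\to H^1(C,V\otimes f_*\Omega^1_X)
\]
are surjective. The cokernel of the first is $H^2$ of the local system of $V$. This vanishes because $\Gamma$ is Zariski dense in $\mathrm{SL}_2$, so that the local system is irreducible and nontrivial. The second map is surjective because $f_*\Omega^1_X/K_C$ has finite support.

After changing $\varepsilon$ by a class from $H^1(C,V)$, we therefore have $\nabla\varepsilon=0$. By Lemma \ref{ext}, the extension
\[
0\to f^*V\to E\to\OO_X\to0
\]
with class $\varepsilon$ has a connection. It is nonsplit on a general fibre $F$.

\emph{The bundle $E$ is not flat.} The function $j$ has a pole, and a nonzero element of $\pi_1(F)=\Z^2$ dies in a neighbourhood of the corresponding singular fibre. The kernel of $\pi_1(F)\to\pi_1(X)$ is thus nonzero. It is invariant under the monodromy group, which has finite index in $\mathrm{SL}_2(\Z)$ because $j$ is nonconstant. So the kernel has finite index, and the universal cover of $X$ contains a finite cover $\widetilde F$ of $F$.

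On $\widetilde F$, the bundle $E$ is a nonsplit extension of $\OO$ by a trivial bundle. It has only $\operatorname{rk}E-1$ independent sections there, so it is nontrivial. Hence $E$ is not flat.

\emph{The general case.} Take the cover $C'\to C$ of \S\ref{covers} for the multiplicities $m_c$. The normalization $X'$ of $X\times_CC'$ is a finite \'etale Galois cover $\pi\colon X'\to X$, and $g(C')\ge2$. Construct $E$ on $X'$ as above. Then $\pi_*E$ has a connection, and $E$ is a direct summand of $\pi^*\pi_*E$. A direct summand of a trivial bundle on the compact curve $\widetilde F$ is trivial. So $\pi_*E$ is nontrivial on the universal cover, and it is not flat.
\end{proof}

\subsection{The remaining elliptic surfaces}

\begin{proposition}\label{ellpos}
If $f\colon X\to C$ is an elliptic fibration with nonconstant $j$-invariant and $\delta(f)\le0$, then $X$ has the Atiyah property.
\end{proposition}

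\begin{proof}
Let $E$ have a connection. Let $F$ denote a general fibre or its class, and let $\omega$ be a K\"ahler class. Indecomposable bundles on an elliptic curve are semistable, so $E|_F$ is semistable of degree zero. For subsheaves $E'\subset E$, the number $c_1(E')\cdot F$ is therefore a nonpositive integer, while $c_1(E')\cdot\omega$ is bounded above. So for small $\epsilon>0$, the K\"ahler class $\omega'=F+\epsilon\omega$ has the following property: if $c_1(E')\cdot\omega'\ge0$, then $c_1(E')\cdot F=0$.

Refine the Harder--Narasimhan filtration for $\omega'$ to a filtration $0=E_0\subset\dots\subset E_n=E$ whose quotients $Q_j$ are torsion-free and stable, with ranks $r_j$ and nonincreasing slopes. Each $E_j$ has nonnegative degree, so $c_1(Q_j)\cdot F=0$ for all $j$. By the Hodge index theorem, $c_1(Q_j)^2\le0$, with equality only if $c_1(Q_j)\in\R F$.

Put $\Delta(Q_j)=2r_jc_2(Q_j)-(r_j-1)c_1(Q_j)^2$. By the Uhlenbeck--Yau theorem and the Kobayashi--L\"ubke inequality \cite{UY,Ko}, applied to the double dual, we have $\Delta(Q_j)\ge0$. Equality holds only if $Q_j$ is locally free and has a projectively flat Hermitian metric. Since
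\[
0=\mathrm{ch}_2(E)=\sum_j\frac{c_1(Q_j)^2-\Delta(Q_j)}{2r_j},
\]
equality holds everywhere. So each $Q_j$ is a Hermitian projectively flat bundle with $c_1(Q_j)=r_j\lambda_jF$, where $\lambda_1\ge\dots\ge\lambda_n$ and $\sum r_j\lambda_j=0$. If all $\lambda_j$ vanish, then $E$ is an iterated extension of unitary flat bundles, and so it is flat \cite{Si,De}.

Suppose instead that $\lambda_1>0$, and let $m$ be the last index with $\lambda_m=\lambda_1$. The second fundamental form of $E_m$ is nonzero. So for some $j\le m<l$ there is a nonzero map
\[
P:=Q_j\otimes Q_l^*\to\Omega^1_X .
\]
The bundle $P$ is Hermitian projectively flat, and $c_1(P)/\operatorname{rk}P=\lambda F$ with $\lambda>0$. In particular, $P$ and its pull-backs to compact curves are polystable. Since $j$ is nonconstant, $\Omega^1_X|_F$ is a nonsplit extension of $\OO_F$ by the conormal bundle $\OO_F$. The image of $P|_F$ in it is polystable of degree zero, so it lies in the conormal bundle.

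Hence $P$ maps into the saturation of $f^*K_C$ in $\Omega^1_X$. This saturation is $f^*K_C\otimes\OO(R)$, where $R=\sum_c(F_c-(F_c)_{\mathrm{red}})$ and $F_c=f^*c$. The double dual of the image of $P$ is therefore a line bundle
\[
M=f^*K_C\otimes\OO(G),\qquad G\le R,
\]
and $P\to M$ is surjective outside a finite set. Semistability gives $M\cdot\omega\geq\lambda F\cdot\omega>0$. It also gives $M\cdot\Theta\ge0$ for every irreducible component $\Theta$ of a fibre.

Now $M\cdot F=-(R-G)\cdot F\le0$. It follows that $M\cdot F=0$, that $G$ is supported on fibres, and that $G\cdot\Theta=0$ for all $\Theta$. By Zariski's lemma, $G=\sum_c x_cF_c$ with rational $x_c$. Since $G$ is integral, $x_c\in\frac1{m_c}\Z$. Since $G\le R$, we have $x_c<1$. So $x_c\le1-1/m_c$, and
\[
M\cdot\omega\le\delta(f)\,F\cdot\omega\le0 .
\]
This is a contradiction.
\end{proof}

The next lemma is a special case of Simpson's correspondence. We include a direct proof.

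\begin{lemma}\label{canon}
On a curve $T$ of genus one, every bundle that admits a connection has a canonical connection. It is preserved by all isomorphisms of pairs consisting of such a curve and such a bundle.
\end{lemma}

\begin{proof}
Write $T=\C/\Lambda$. The monodromy matrices of a connection commute, so they have commuting logarithms. Hence the bundle is isomorphic to the trivial smooth bundle with the operator $\bar\partial+B\,d\bar z$, for a constant matrix $B$. Let $B^\dagger$ act by $\bar\lambda$ on the generalized $\lambda$-eigenspace of $B$, and take the flat connection $d+B\,d\bar z-B^\dagger dz$. This formula is invariant under affine changes of $z$.

Consider a holomorphic map between two such bundles, with matrices $B$ and $B'$, and expand it in a Fourier series $\sum\phi_\xi e^{\xi\bar z-\bar\xi z}$. Holomorphy says that $(B'+\xi)\phi_\xi=\phi_\xi B$. This implies $(B'^\dagger+\bar\xi)\phi_\xi=\phi_\xi B^\dagger$, so the map is horizontal. In particular the connection does not depend on the choices.
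\end{proof}

\begin{proposition}\label{isotriv}
If $X$ has an elliptic fibration $X\to C$ with constant $j$-invariant, then $X$ has the Atiyah property.
\end{proposition}

\begin{proof}
Since $j$ is constant, stable reduction produces only smooth fibres, and the monodromy is finite. So there is a finite Galois cover $C'\to C$, with group $G$, such that the relatively minimal model $Y\to C'$ of $X\times_CC'$ is a principal bundle under an elliptic curve $T$. By uniqueness of this model, $G$ acts on $Y$. Choose a smooth $G$-surface $Z$ with an equivariant bimeromorphic morphism $q\colon Z\to Y$, such that the induced map $p\colon Z\to X$ is a morphism. The surfaces $Z$ and $Y$ are K\"ahler.

As $Y$ is K\"ahler and the monodromy is trivial, $H^1(Y,\C)\to H^1(T,\C)$ is surjective. So the holomorphic $1$-forms on $Y$ that vanish on the fibres form a hyperplane in $H^0(Y,\Omega^1_Y)$. Let $\zeta$ span a $G$-invariant complement. Its kernel is a $G$-invariant foliation transverse to the fibres. Over a disc $\Delta\subset C'$, this foliation identifies $Y$ with $\Delta\times T$.

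Let $(E,\nabla)$ be a bundle with a connection on $X$. As in Lemma \ref{bir}, $p^*(E,\nabla)=q^*(E_Y,\nabla_Y)$ for a $G$-equivariant bundle with connection on $Y$. Define $\nabla'$ on $E_Y$ to be $\nabla_Y$ along the leaves, and the canonical connection of Lemma \ref{canon} along the fibres. It is $G$-invariant. Over $\Delta\times T$, parallel transport along the leaves identifies $E_Y$ with the pull-back of a bundle on $T$. By Lemma \ref{canon}, it identifies $\nabla'$ with the pull-back of the canonical connection. So $\nabla'$ is holomorphic and flat.

The difference $q^*\nabla'-p^*\nabla$ is a $G$-invariant holomorphic $1$-form with values in $p^*\mathcal End\,E$. It equals $p^*A$, where $A$ is $1/|G|$ times its trace under $p$. The trace of a holomorphic form under a proper generically finite map is holomorphic. Thus $\nabla+A$ is a flat holomorphic connection on $E$.
\end{proof}

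\begin{proof}[Proof of Theorem \ref{C}]
One direction is Proposition \ref{ellneg}. For the other, suppose that $X$ does not have the Atiyah property. By Lemma \ref{bir} its Kodaira dimension is one, so it has an elliptic fibration $f$. By Propositions \ref{isotriv} and \ref{ellpos}, the $j$-invariant is nonconstant and $\delta(f)>0$.
\end{proof}

\section{Products of curves}

A bundle is \emph{simple} if its only endomorphisms are scalars.

\begin{lemma}\label{blocks}
On any compact curve $C$ of genus $g\ge2$ there are simple bundles $S,V$ of degree zero, a map $s\colon S\to V$ and a class $\xi\in H^1(S)$ such that:
\begin{enumerate}
\item[(1)] $S$, $S^*$, $V$ and $V^*$ have no nonzero sections, and $\Hom(V,S)=0$;
\item[(2)] $\Hom(S,V)=\C s$, and $s$ is not horizontal for any connections on $S$ and $V$;
\item[(3)] $s\xi\ne0$ in $H^1(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ and $Q$ be general stable bundles of rank three and of degrees $1$ and $-1$. Hirschowitz's theorem \cite[Theorem 1.2]{RT} says that the tensor product of two general stable bundles has $H^0=0$ or $H^1=0$. Taking one factor of rank one, the same holds for a single general stable bundle. The Euler characteristics
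\[
\chi(P)=\chi(Q^*)=1-3(g-1),\qquad\chi(Q^*\otimes P)=6-9(g-1)
\]
are negative. So $P$, $Q^*$ and $Q^*\otimes P$ have $H^0=0$ and $H^1\ne0$. Let $0\to P\to V\to Q\to0$ be a nonsplit extension. The bundle $V$ is simple, because $P$ and $Q$ are simple and $\Hom(P,Q)=\Hom(Q,P)=0$.

Fix $p\in C$, and let $S$ be the kernel of a general surjection $P\to\C_p$. The pairs $S\subset P$ with quotient $\C_p$ form an irreducible family, and every bundle of rank three and degree zero occurs as an $S$. So a general pair has $S$ stable. Let $s$ be the inclusion $S\subset P\subset V$.

Property (1) follows from stability and the vanishings above, using $\Hom(Q,S)\subset\Hom(Q,P)=0$.

For (2), stability gives $\Hom(S,Q)=0$, so $\Hom(S,V)=\Hom(S,P)$. A nonzero map $S\to P$ is injective: otherwise its image would have rank at most two and degree at least one, and would destabilize $P$. So the determinant
\[
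\Hom(S,P)\to H^0(\OO_C(p))=\C
\]
is a cubic form with no nontrivial zero. Hence $\dim\Hom(S,P)=1$. The rank of $s$ drops at $p$, whereas a horizontal map has constant rank.

For (3), the map $H^1(S)\to H^1(P)\neq0$ is surjective. The map $H^1(P)\to H^1(V)$ is injective because $H^0(Q)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
If one factor has genus at most one, apply Lemma \ref{bir} or Proposition \ref{isotriv}. Now let $C_1$ and $C_2$ have genus at least two, with canonical bundles $K_1$ and $K_2$. Choose data $(S,V,s,\xi)$ on $C_1$ and $(S',V',s',\xi')$ on $C_2$ as in Lemma \ref{blocks}. Let
\[
0\to S\xrightarrow{\ \iota\ }U\to\OO_{C_1}\to0
\]
be the extension with class $\xi$. It is nonsplit, so by (1) the bundle $U$ is simple and $\Hom(U,S)=\Hom(V,U)=0$. By (2) and (3), no nonzero map $S\to V$ extends to $U$. Since $H^0(V)=0$, we also get $\Hom(U,V)=0$.

On $C_1\times C_2$, put $A_1=U\boxtimes S'$, $A_2=V\boxtimes V'$ and $B=S\boxtimes\OO_{C_2}$. Using the K\"unneth formula, define
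\[
0\to A_1\oplus A_2\to E\to B\to0
\qquad\text{by the class}\qquad
\varepsilon=(\iota\otimes\xi',\ s\otimes s'\xi').
\]

\emph{The bundle $E$ has a connection.} Choose connections on $S,V,S',V'$ by the Weil--Atiyah theorem. By (1) and Serre duality, $H^1$ vanishes for each of $S\otimes K_1$, $V\otimes K_1$, $S'\otimes K_2$ and $V'\otimes K_2$. This has three consequences:
\begin{itemize}
\item by Lemma \ref{ext}, $U$ has a connection for which $\nabla\iota=0$;
\item $\nabla\xi'=0$ and $\nabla(s'\xi')=0$;
\item the map $\nabla s\colon S\to V\otimes K_1$ extends to a map $\Phi\colon U\to V\otimes K_1$.
\end{itemize}
For the product connections, the first two give $\nabla\varepsilon=(0,\nabla s\otimes s'\xi')$. Subtract from the connection on $A_1\oplus A_2$ the off-diagonal term $\Phi\otimes s'\colon A_1\to A_2\otimes K_1$. This subtracts $(0,\Phi\iota\otimes s'\xi')$ from $\nabla\varepsilon$, which therefore becomes zero. By Lemma \ref{ext}, $E$ has a connection.

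\emph{The bundle $E$ is not flat.} Suppose that $D=D_1+D_2$ is a flat connection on $E$, where $D_\nu$ differentiates along $C_\nu$. The subbundle $A_1\oplus A_2$ is preserved by $D_1$ because $\Hom(S',\OO)=\Hom(V',\OO)=0$. It is preserved by $D_2$ because $\Hom(U,S)=\Hom(V,S)=0$.

Since $\Hom(U,V)=\Hom(V,U)=0$, the operator $D_2$ preserves $A_1$ and $A_2$ separately. Since $U$ and $V$ are simple, it acts on them through connections on $S'$ and $V'$. By (2), the block $A_1\to A_2\otimes K_1$ of $D_1$ has the form $\psi\otimes s'$ with $\psi\in\Hom(U,V\otimes K_1)$. The corresponding block of the curvature is $\pm\psi\otimes D_2s'$. By (2) again, $D_2s'\ne0$, so $\psi=0$.

Thus $D$ preserves $A_1$. It induces a connection on $E/A_1$ that preserves $A_2$, and $E/A_1$ is the extension of $B$ by $A_2$ with class $s\otimes s'\xi'$. Since $V'$ and $\OO_{C_2}$ are simple, $D_1$ acts on $A_2$ and $B$ through connections on $V$ and $S$. The $K_1$-component of the condition in Lemma \ref{ext} now reads
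\[
D_1s\otimes s'\xi'=0\qquad\text{in }\Hom(S,V\otimes K_1)\otimes H^1(V').
\]
The first factor is nonzero by (2), and the second by (3). This contradiction completes the proof.
\end{proof}

\end{document}
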